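\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\sS{\mathsf{S}}
\newcommand\sU{\mathsf{U}}
\title{Surfaces on which the fractal Weyl law is attained}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\delta\in(0,1)$, we construct a smooth surface, Euclidean near infinity, whose trapped set is hyperbolic of dimension $1+2\delta$, and whose Laplacian has $\asymp R^{1+\delta}$ resonances of real part at most $R$ in a fixed strip. The fractal Weyl upper bound is therefore sharp. On a set of frequencies of positive lower density, we also show that the leading resonances form a narrow band at half the classical escape rate, and we count them.
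\end{abstract}

\section{Introduction}

Let $(X,g)$ be a Riemannian surface which is \emph{Euclidean near infinity}: outside a compact set, it is isometric to finitely many copies of the exterior of a disc in $\R^2$. The distorted plane wave of frequency $\lambda$ arriving from one of these ends in the direction $e$ is
\[
E_\lambda=(1-\chi_0)e^{i\lambda x\cdot e}-(-\Delta-\lambda^2)^{-1}[\Delta,\chi_0]e^{i\lambda x\cdot e},
\]
where $1-\chi_0$ is a cut-off to that end and the resolvent is the outgoing one. The resolvent, and with it $E_\lambda$, continues meromorphically across the positive real axis. The poles of the resolvent are the \emph{resonances}.

Let $K\subset S^*X$ be the set of geodesics which stay bounded in both time directions. Suppose that $K$ is hyperbolic, and let $\mathcal P(s)$ be the topological pressure of $-s$ times the logarithm of the unstable Jacobian. When the curvature is nonpositive and $\mathcal P(1/2)<0$, Ingremeau \cite{Ing2} writes $E_\lambda$ as an absolutely convergent sum of Lagrangian states indexed by words. Bounding such sums term by term also excludes high frequency resonances in any strip strictly above the line $\Im\lambda=\mathcal P(1/2)$ \cite{NZ09}. Below that line, the poles are governed by interference between words, and the basic question is how many there are. Counting with multiplicity, set
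\[
N_\beta(R)=\#\{\text{resonances }\lambda\,;\ 1\le\Re\lambda\le R,\ \Im\lambda\ge-\beta\}.
\]
Suppose that $K$ has \emph{pure dimension} $1+2\delta$, so that its $r$-neighbourhood in $S^*X$ has volume $O(r^{2-2\delta})$. Sj\"ostrand and Zworski \cite{SZ07}, following \cite{Sj90}, proved that for every $\beta$,
\begin{equation}\label{upper}
N_\beta(R+1)-N_\beta(R)\le C_\beta R^{\delta}\qquad (R\ge1).
\end{equation}
The \emph{fractal Weyl law} is the conjecture that this order of growth is attained when $\beta$ is large enough \cite{LSZ,Zw17}. To our knowledge, it has not been verified for any Laplacian or Schr\"odinger operator with non-integer $\delta$. We give examples for every $\delta$.

\begin{theorem}\label{main}
Let $\delta\in(0,1)$. There is a smooth surface $(X,g)$, Euclidean near infinity, whose trapped set is hyperbolic and of pure dimension $1+2\delta$, such that for every $\beta\ge1/2$ and all large $R$,
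\[
C_\beta^{-1}R^{1+\delta}\le N_\beta(R)\le C_\beta R^{1+\delta}.
\]
Moreover, $N_\beta(R+1)-N_\beta(R)\ge C_\beta^{-1}R^\delta$ for all $R$ in a set of positive lower density.
\end{theorem}

\paragraph{Location of the resonances}
Theorem \ref{band} below is more precise. In a geometric sequence of frequency intervals, the leading resonances lie in a narrow band around $\Im\lambda=-(1-\delta)/2$, with no resonances above the band or just below it. Up to a small error, $1-\delta$ is the classical escape rate $-\mathcal P(1)$. Concentration at half this rate was observed numerically in \cite{LSZ}.

\paragraph{Scope of the result}
We do not prove the conjecture for all hyperbolic trapped sets, nor for surfaces of constant curvature. Our surfaces are special. They are $C^1$-small, compactly supported perturbations of a surface of revolution with two ends, and their curvature changes sign. They satisfy the pressure condition when $\delta<1/2$ and violate it when $\delta>1/2$.

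\paragraph{Strategy of the proof}
We first realize an exactly affine horseshoe, with $A$ branches and expansion $J$, as the trapped set of a geodesic flow. At frequencies of order $J^n$, a wave resolves the $A^n$ words of length $n$. One period of the dynamics acts on these words through $A\times A$ blocks. Because the horseshoe is affine, all blocks equal $(e^{\pm i\vartheta ab})_{a,b}$ up to phases, with the same $\vartheta$. When $\vartheta$ is near $2\pi/A$, they are nearly discrete Fourier transforms. The effective operator is then close \emph{in norm} to a multiple of a unitary matrix, which keeps its eigenvalues away from zero.

\paragraph{Relation to other works}
Upper bounds in other settings are proved in \cite{GLZ,DD,NSZ14}, and improved ones near the real axis in \cite{Naud,Dy19}. Lower bounds have been much weaker. A single hyperbolic orbit produces linearly many resonances \cite{GS}. For convex co-compact surfaces, the wave trace gives $R^{1-\varepsilon}$ resonances in some strip along a sequence of $R$ \cite{GZ}.

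The closest earlier results concern open baker's maps. Nonnenmacher and Zworski \cite{NZ07} proved the fractal Weyl law for a toy model, obtained by replacing the Fourier transform with the Walsh transform. Our unitary matrix has the shape of theirs, with additional phases. For the usual quantization, Dyatlov and Jin \cite{DJ} singled out the alphabets on which the Fourier matrix is a multiple of a unitary matrix, and numerically observed a band of eigenvalues for them. We use that algebraic mechanism. The reduction to a Poincar\'e section by a Grushin problem follows \cite{GS,SZ02,NSZ11}, and the metric is built with the classical Abel inversion for stratified media.

\paragraph{Organisation of the paper}
Section \ref{sec:hyp} states a dynamical hypothesis. Section \ref{sec:main} states that it can be satisfied and that it determines the leading resonances, and deduces Theorem \ref{main}. These two statements are proved in Sections \ref{sec:class} and \ref{sec:quant}. Appendix \ref{app} lists the standard semiclassical facts we use.

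\section{General assumptions}\label{sec:hyp}

Fix an odd integer $A\ge3$ and a real number $J>A$. Put
\[
\delta=\frac{\log A}{\log J},\qquad \nu=\frac{1-\delta}2,\qquad T=\log J,\qquad \eta=\sqrt{A/J}=e^{-\nu T}.
\]
We always assume that $\eta$ is smaller than a suitable absolute constant. The letter $C$ denotes absolute constants, while $C_*$ may depend on the surface but not on the frequency. Define
\[
\cA=\{a\in\Z\,;\ |a|<A/2\},\qquad \gamma_a(y)=a+(-1)^ay/J\quad(a\in\cA).
\]
The maps $\gamma_a$ send $[-4A,4A]$ to disjoint subintervals of $[-A,A]$. Their attractor $\mathcal C$ is a self-similar Cantor set of dimension $\delta$.

\begin{hyp}[Affine horseshoe]\label{H}
The surface $X$ is Euclidean near infinity. There are two disjoint discs $\Sigma_\pm\subset S^*X$ transverse to the unit speed geodesic flow, each identified with the square $[-4A,4A]^2\ni(y,\xi)$, and real numbers $\kappa\ne0$ and $(T_a)_{a\in\cA}$. The Liouville form equals $\kappa\xi\,dy$ on $\Sigma_\pm$, and the following holds.

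(i) For $a\in\cA$ and $(y,\xi)$ in the square, the trajectory of $(\gamma_a(y),\xi)\in\Sigma_\pm$ next meets $\Sigma_+\cup\Sigma_-$ at time $T_a+\kappa ay$, at the point $(y,\gamma_a(\xi))\in\Sigma_\pm$.

(ii) If the past of $\rho\in\Sigma_\pm$ is bounded, or meets $\Sigma_+\cup\Sigma_-$ again, then $\rho$ is one of the arrival points in (i).

(iii) Every trapped trajectory passes through $\mathcal C\times\mathcal C\subset\Sigma_\pm$, for one choice of sign.

(iv) We have $|T_a-T|+|\kappa|A^2\le\eta$ for all $a$.
\end{hyp}

The two discs will correspond to the two directions of travel. By (i) and (iii), $K$ is the suspension of two full shifts on $A$ symbols. It is hyperbolic and of pure dimension $1+2\delta$. By (iv), $\mathcal P(s)=\delta-s+O(\eta)$ for $0\le s\le1$.

\section{Main results}\label{sec:main}

\begin{theorem}\label{exist}
If $A\equiv1\pmod 4$ and $\eta$ is small enough, there is a smooth surface satisfying Hypothesis \ref{H}.
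\end{theorem}

\begin{theorem}\label{band}
Assume Hypothesis \ref{H} with $\eta$ small enough, and set
\[
\Lambda_n=\frac{2\pi J^{n-1}}{|\kappa|A}.
\]
Let $n$ be large and let $\mathcal J$ be a subinterval of $[\Lambda_n,(1+J^{-1})\Lambda_n]$. Then every resonance with $\Re\lambda\in\mathcal J$ and $\Im\lambda\ge-\nu-1/T$ satisfies
\[
|\Im\lambda+\nu|\le C\eta/T .
\]
The number of these resonances is
\[
A^n\Big(\frac{T|\mathcal J|}{\pi}\big(1+O(\eta^{1/4})\big)+O(1)\Big),
\]
with absolute implied constants.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A\equiv1\pmod4$ large and $J=A^{1/\delta}$. Then $\eta$ is small, $T$ is large and $\nu+1/T<1/2$. Let $X$ be given by Theorem \ref{exist}. The upper bound follows from (\ref{upper}).

Since $A^n\asymp\Lambda_n^\delta$, Theorem \ref{band} gives $N_{1/2}(R+1)-N_{1/2}(R)\ge R^\delta/C_*$ whenever $n$ is large and $[R,R+1]\subset[\Lambda_n,(1+J^{-1})\Lambda_n]$. These $R$ have positive lower density, because $\Lambda_{n+1}=J\Lambda_n$. Summing over the last such interval below $R$ gives $N_{1/2}(R)\ge R^{1+\delta}/C_*$.
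\end{proof}

\section{Proof of the result concerning the classical dynamics}\label{sec:class}

Write $T=m\tau$, with $m\ge6$ even and $\tau\in[1,2]$. Put $\mu=e^\tau$ and $c=\cosh\tau$, so that $2c=\mu+\mu^{-1}>3$. We first find an affine horseshoe in a recurrence
\begin{equation}\label{rec}
x_{j+1}+x_{j-1}=G_j(x_j),\qquad G_{j+m}=G_j=G_{-j},
\end{equation}
and then realize this recurrence by geodesics.

\subsection{A recurrence with an affine horseshoe}

Choose a diffeomorphism $\Theta$ of $\R$ with $C^{-1}\le\Theta'\le C$, which equals $x/\mu$ except within distance $1/4$ of the odd letters $a\in\cA$, and such that near those letters
\[
\Theta(x)=\frac a\mu+\frac{x-a}{\mu-1/c}\qquad\text{for }|x-a|\le C^{-1}.
\]
Next choose a smooth function $G_0$, equal to $2cx$ for $|x|\ge A$, such that
\begin{align}
G_0(x)&=2a/\mu+2c(-1)^a(x-a)&&\text{for }a\in\cA,\ |x-a|\le C^{-1},\label{G0a}\\
|G_0(x)-2\Theta(x)|&\ge C^{-1}\operatorname{dist}(x,\cA)&&\text{for all }x.\label{G0b}
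\end{align}
This is possible. Indeed, (\ref{G0a}) makes $G_0-2\Theta$ vanish at $a$ with a slope of sign $(-1)^a$, the two extreme letters are even, and $G_0-2\Theta$ has the sign of $x$ for $|x|\ge A$. Finally, set
\[
G_{\pm1}(x)=\Theta^{-1}(x)+x/\mu,\qquad G_j(x)=2cx\quad(2\le|j|\le m/2).
\]
All the $G_j$ equal $2cx$ for $|x|\ge A$.

A solution of (\ref{rec}) can be written
\begin{equation}\label{coord}
x_j=\mu^jy+\mu^{-j}\xi/J\quad(-m<j<0),\qquad x_j=\mu^jy_1/J+\mu^{-j}\xi_1\quad(0<j<m).
\end{equation}
Since $\mu^m=J$, the map $F(y,\xi)=(y_1,\xi_1)$ is the period map of the recurrence.

\begin{lemma}\label{aff}
There is an absolute $c_0>0$ such that, if $|y_1|,|\xi|\le c_0J$, then $F(y,\xi)=(y_1,\xi_1)$ if and only if $y=\gamma_a(y_1)$ and $\xi_1=\gamma_a(\xi)$ for some $a\in\cA$.
\end{lemma}

\begin{proof}
The equations at $j=\pm1$ read
\[
x_{-1}=\Theta\big(x_0+(\mu^2-1)\xi/J\big),\qquad x_1=\Theta\big(x_0+(\mu^2-1)y_1/J\big).
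\]
With the equation at $j=0$ and (\ref{G0b}), this gives $|x_0-a|\le Cc_0$ for some $a\in\cA$. Hence $x_0$ and $x_{\pm1}$ lie in the intervals around $a$ and $a/\mu$ on which $G_0$ and $G_{\pm1}$ are affine. The slopes of $G_{-1},G_0,G_1$ there are $(2c,2c,2c)$ if $a$ is even, and $(2c-1/c,-2c,2c-1/c)$ if $a$ is odd. For $M(k)=\left(\begin{smallmatrix}k&-1\\1&0\end{smallmatrix}\right)$ we have
\[
M(k)M(l)M(k)=\begin{pmatrix}k(kl-2)&1-kl\\kl-1&-l\end{pmatrix},
\]
and therefore $M(2c-1/c)M(-2c)M(2c-1/c)=-M(2c)^3$.

The sequence $a\mu^{-|j|}$, $|j|<m$, is a solution, with $y=\xi_1=a$ and $y_1=\xi=0$. Subtracting it, we get
\[
(y_1/J,\ \xi_1-a)=(-1)^a(y-a,\ \xi/J),
\]
which is the claim. Conversely, the solution of the affine equations with these data stays in the intervals above, so it solves (\ref{rec}).
\end{proof}

\subsection{Realizing the recurrence by geodesics}

Let $X=\R_q\times(\R/T\Z)_t$ carry the metric $g^0=dq^2+\varrho(q)^2dt^2$. Here $\varrho$ is even and convex, equals $\cosh q$ near $0$, and has slope $2\pi/T$ for large $q$. This surface has two Euclidean ends. Its only trapped geodesic is the waist $\{q=0\}$, run in either direction. Lift a neighbourhood of the waist to the hyperbolic half-plane, so that the point $t$ of the waist becomes $ie^t$. Put $b_j=e^{j\tau}$ and $o_j=ib_j$.

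A polynomial $Q$ of degree at most two defines a Killing field, acting on the boundary as $Q(x)\partial_x$. Its momentum along the geodesic from $u$ to $v$ is $2Q(u,v)/(v-u)$, where $Q(u,v)$ is the polar form of $Q$. Let $X_j$ be the field associated to
\[
Q_j=-\frac{(x-b_j)^2}{2b_j}\quad(j\text{ even}),\qquad Q_j=-\frac{(x-b_{j-1})(x-b_{j+1})}{b_{j+1}-b_{j-1}}\quad(j\text{ odd}),
\]
and let $p_j$ be its momentum. The field $X_j$ is tangent to the waist at $o_j$, and its orbit through $o_j$ is not a geodesic. On the waist, oriented by increasing $t$, the value $p_j^0$ of $p_j$ is $1$ for even $j$ and $\coth\tau$ for odd $j$. Direct computation gives
\begin{equation}\label{rel}
\begin{aligned}
&p_{j-1}+p_{j+1}=2p_j\coth\tau,\qquad [X_{j\pm1},X_j]=\pm X_j&&(j\text{ even}),\\
&p_{j-1}p_{j+1}=(p_j^2-1)\sinh^2\tau&&(j\text{ odd}).
\end{aligned}
\end{equation}
For geodesics near the oriented waist, define
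\[
x_j=\log p_j\quad(j\text{ even}),\qquad x_j=(p_j-\coth\tau)\sinh\tau\quad(j\text{ odd}).
\]
We draw three consequences from (\ref{rel}).
\begin{itemize}
\item We have $x_{j+1}+x_{j-1}=G_j^0(x_j)$, with $G_j^0(x)=2cx+O(x^2)$.
\item The pair $(x_j,x_{j+1})$ is a system of coordinates on the space of geodesics, in which the symplectic form is $\pm dx_j\wedge dx_{j+1}/\sinh\tau$.
\item The flow of $X_j$ for time $D$ fixes $x_j$. It changes $x_{j+1}$ by $\pm D$ for odd $j$, and by $\pm Dp_j\sinh\tau$ for even $j$.
\end{itemize}

Let $\epsilon>0$ be small. In the rest of this section, implied constants may depend on $A$ and $J$ but not on $\epsilon$.

\begin{lemma}\label{lens}
Let $D_j=D_{j+m}$ be smooth functions supported within $O(\epsilon)$ of $p_j^0$, with $D_j'=O(1)$. There is a smooth metric $g$, equal to $g^0$ outside fixed small discs around the points $o_j$, such that $\|g-g^0\|_{C^1}=O(\sqrt\epsilon)$ and the following holds. A geodesic of $g$ which stays in a fixed small neighbourhood of the oriented waist leaves the $j$-th disc along the image under $\exp(D_j(p_j)X_j)$ of the hyperbolic geodesic along which it entered.
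\end{lemma}

\begin{proof}
Near $o_j$, write $g^0=ds^2+f_0(s)^2d\theta^2$ with $X_j=\partial_\theta$ and $f_0'>0$. Along the waist, $f_0$ has a strict minimum $p_j^0$ at $o_j$.

Consider any increasing profile $f$, and write $ds=\sigma(f)\,df$. A geodesic of $ds^2+f^2d\theta^2$ with momentum $p$ which crosses the level $f=b$ inwards turns at $f=p$. When it is back at that level, $\theta$ has increased by
\[
2\int_p^b\frac{p\,\sigma(f)\,df}{f\sqrt{f^2-p^2}} .
\]
Let $\sigma_0$ correspond to $f_0$, and take $\sigma=\sigma_0+\sigma_1$, where
\[
\sigma_1(f)=-\frac{f^2}{\pi}\int_f^\infty\frac{(D_j(p)/p)'}{\sqrt{p^2-f^2}}\,dp .
\]
The function $\sigma_1$ is smooth, is $O(\sqrt\epsilon)$, and vanishes above a level $b=p_j^0+O(\epsilon)$. By Abel's inversion formula, it adds exactly $D_j(p)$ to the increment of $\theta$. The profile $f$ which equals $f_0$ above the level $b$ and satisfies $f'=1/\sigma(f)$ has $\|f-f_0\|_{C^1}=O(\sqrt\epsilon)$.

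Set $g=ds^2+(f_0+\chi_j(f-f_0))^2d\theta^2$, where $\chi_j$ is a fixed cut-off equal to $1$ near $o_j$. The points close to the waist at which $f_0\le b$ are close to $o_j$. So the geodesics under consideration only see the metric $ds^2+f^2d\theta^2$, and the lemma follows.
\end{proof}

Let $\psi\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and put
\[
G_j^\epsilon(x)=G_j^0(x)+\psi\Big(\frac{x}{J\epsilon}\Big)\big(\epsilon G_j(x/\epsilon)-G_j^0(x)\big).
\]
The difference $G_j^\epsilon-G_j^0$ is supported in $|x|\le2J\epsilon$, and its derivative is $O(1)$. By the third consequence above, we can choose the $D_j$ in Lemma \ref{lens} so that the geodesics of $g$ near the oriented waist satisfy exactly
\begin{equation}\label{receps}
x_{j+1}+x_{j-1}=G_j^\epsilon(x_j).
\end{equation}
Here $x_j$ is well defined, because $p_j$ is conserved across the $j$-th disc. As long as $|x_j|\le J\epsilon$, the numbers $x_j/\epsilon$ solve (\ref{rec}). Since $G_{-j}=G_j$, we can make the construction invariant under the reflection $t\mapsto-t$.

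\subsection{Proof of Theorem \ref{exist}}

On the section $t=-3\tau/2$, define coordinates $(y,\xi)$ by applying (\ref{coord}) to $(x_{-2}/\epsilon,x_{-1}/\epsilon)$. The symplectic form becomes $\kappa\,d\xi\wedge dy$, with $|\kappa|=2\epsilon^2/J$. So the Liouville form is $\kappa\xi\,dy+dS$ on the square $[-4A,4A]^2$, with $S=O(\epsilon)$. Moving each point along the flow for time $-S$, we obtain a disc $\Sigma_+$ on which the Liouville form is $\kappa\xi\,dy$. Let $\Sigma_-$ be its reflection.

The trajectories in (i) have $|x_j|\le CA\epsilon\le J\epsilon$, so Lemma \ref{aff} gives the stated return map. The differential of the return time is the difference between the Liouville forms at the two ends, namely
\[
\kappa\gamma_a(\xi)\,dy-\kappa\xi\,d\gamma_a(y)=\kappa a\,dy .
\]
This proves (i). As $\epsilon\to0$, the return times tend to $T$ and $\kappa$ tends to $0$, which gives (iv).

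Call a piece of geodesic \emph{confined} if each of its two ends either stays bounded or is a point of $\Sigma_+\cup\Sigma_-$. Let $\mathcal N$ be a fixed small neighbourhood of the two oriented waists. For $\epsilon$ small, every confined piece lies in $\mathcal N$. Indeed, for $g^0$, a unit vector outside $\mathcal N$ goes to infinity in at least one time direction without approaching the oriented waists. By compactness, it leaves the region of the perturbation for good within a uniformly bounded time. The geodesic vector fields of $g$ and $g^0$ differ by $O(\sqrt\epsilon)$, so the same holds for $g$ by Gronwall's lemma.

By symmetry, we may assume that the confined piece travels in the positive direction. It then satisfies (\ref{receps}). If $\mathcal N$ is small enough, we have $|G_j^\epsilon(x_j)|\ge\frac52|x_j|$ whenever $|x_j|\ge A\epsilon$. At an end lying on $\Sigma_+$, we have $|x_j|\le CA\epsilon$. Applying (\ref{receps}) at an index where $|x_j|$ is close to its supremum, we conclude that $|x_j|\le CA\epsilon$ along the whole piece.

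The piece therefore follows (\ref{rec}). By (\ref{coord}), each of its periods has $|y_1|,|\xi|\le CA\le c_0J$, so each is one of the affine steps of Lemma \ref{aff}. The maps $\gamma_a$ are contractions of $[-4A,4A]$. Hence all successive points of the piece lie in the square, and they lie in $\mathcal C\times\mathcal C$ if the geodesic is trapped. This proves (ii) and (iii). \qed

\section{Proof of the result concerning the resonances}\label{sec:quant}

We assume Hypothesis \ref{H}. Let $n$ be large, and let $h>0$ satisfy $|h^{-1}/\Lambda_n-1|\le2/J$. We write $\lambda=h^{-1}+\omega$, where $\omega$ lies in
\[
\Omega=\{|\Re\omega|<10/T,\ \ -\nu-2/T<\Im\omega<1\},
\]
and we set $\zeta=\eta e^{i\lambda T}$. On $\Omega$ we have $|\omega|\le2$ and $|\zeta|\le e^2$.

Let $P=-h^2\Delta$, and let $P_{\rm sc}$ be its complex scaled version (Appendix \ref{app}). Put $I=[-2A,2A]$, and fix $\chi\in C_c^\infty(I;[0,1])$ equal to $1$ near $[-A,A]$. We write $\|r\|_{H^1_h}=\|r\|_{L^2}+\|hr'\|_{L^2}$.

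\subsection{Reduction to a transfer operator}

For constants $\varepsilon_a$ of modulus one, define
\begin{equation}\label{L}
L_\lambda v(y)=J^{-1/2}\sum_{a\in\cA}\varepsilon_a\,e^{i\lambda(T_a+\kappa ay)}\,v(\gamma_a(y)).
\end{equation}
From now on, functions of $y$ have two components, one for each of $\Sigma_\pm$. The operator $L_\lambda$ acts separately on each. The $\varepsilon_a$ may depend on the component and on $h$, but not on $\omega$.

\begin{proposition}\label{red}
There are constants $\varepsilon_a$, and operators $\mathcal I:L^2(\R)^2\to L^2(X)$ and $\mathcal T:L^2(X)\to H_h^1(\R)^2$, holomorphic in $\omega$ and bounded uniformly in $h$, with the following property. Suppose that the Fourier transform of $\phi$ is supported in $[-|\kappa|A/h,|\kappa|A/h]$, and that $u\in H^2(X)$ solves
\[
(P_{\rm sc}-h^2\lambda^2)u=h\,\mathcal I\phi .
\]
Then $v=\mathcal Tu$ satisfies
\begin{equation}\label{model}
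v=\chi\,(L_\lambda v+\phi)+r,\qquad \|u\|_{L^2}+h^{-1}\|r\|_{H^1_h}\le C_*\big(\|v\|_{L^2}+\|\phi\|_{L^2}\big).
\end{equation}
\end{proposition}

\begin{proof}
We describe the construction for one disc $\Sigma$. Take a thin flow box $|s|\le3s_0$ over $\Sigma$, and the operator $U$ of (A3), so that $P-h^2\lambda^2$ becomes $2h(D_s-\omega)+O(h^2)$. Let $\beta_-,\beta_0,\beta_+$ be bump functions of integral one, supported in $(-2s_0,-s_0)$, $(-s_0,0)$ and $(0,s_0)$ respectively. Let $\chi_1\in C_c^\infty((-3A,3A))$ equal $1$ near $I$. Define
\[
\mathcal I\phi=-2iU^*\big(e^{i\omega s}\beta_0(s)\chi_1\phi\big),\qquad v^\pm=\int\beta_\pm(s)e^{-i\omega s}Uu(s,\cdot)\,ds,
\]
and $\mathcal Tu=\chi(y)\chi(hD_y/\kappa)v^+$. In this proof, $O(h^k)$ stands for $O(h^k)(\|u\|+\|\phi\|)$.

Microlocally in the box, the equation reads $\partial_s(e^{-i\omega s}Uu)=\beta_0\chi_1\phi+O(h)$. Hence, microlocally in the square,
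\begin{equation}\label{jump}
v^+=v^-+\chi_1\phi+O(h).
\end{equation}

The source $\mathcal I\phi$ is microlocalized in the part of the box over $\{|y|\le3A,\ |\xi|\le A\}$. The arrival points in Hypothesis \ref{H}(i) also have $|\xi|\le A$. By Hypothesis \ref{H}(ii) and (A2), $v^+$ is $O(h^\infty)$ at the points of the square where $|\xi|>A$. In particular, $v=v^++O(h^\infty)$ microlocally near the part of the square where $|y|\le A$. For the same reason, $v^-$ is $O(h^\infty)$ in the square outside the sets $\{(y,\gamma_a(\xi));\ |\xi|\le A\}$. So is $L_\lambda v$.

Near the $a$-th of these sets, follow the tube of trajectories given by Hypothesis \ref{H}(i). It contains no source between the two boxes. By (A3), $v^-$ is obtained there from $v^+$, up to $O(h)$, by a flat Fourier integral operator quantizing $(\gamma_a(y),\xi)\mapsto(y,\gamma_a(\xi))$, followed by multiplication by $e^{i\omega(T_a+\kappa ay)}$. The operator $v\mapsto J^{-1/2}e^{i\kappa ay/h}v\circ\gamma_a$ is flat and quantizes the same map. The two operators therefore agree up to a constant of modulus one and an error $O(h)$. This defines $\varepsilon_a$, and gives
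\[
v^-=L_\lambda v+O(h)\quad\text{microlocally in the square.}
\]
Insert this in (\ref{jump}) and apply $\chi(y)\chi(hD_y/\kappa)$. We obtain the equation in (\ref{model}) with $r=O(h)$ in $L^2$. The same bound holds in $H_h^1$, since all terms are compactly microlocalized.

Finally, let $B$ be microsupported in $0<s<s_0$ over a small neighbourhood of $\mathcal C\times\mathcal C$, on both discs, and elliptic over $\mathcal C\times\mathcal C$ at $s=s_0/2$. There $Uu=e^{i\omega s}v+O(h)$, so $\|Bu\|\le C_*\|v\|+O(h)$. By Hypothesis \ref{H}(iii) and (A2), we get $\|u\|\le C_*(\|v\|+\|\phi\|)$ for $h$ small.
\end{proof}

\subsection{The transfer operator at the scale of the wavelength}

For a word $w=w_1\dots w_k$, put $\gamma_w=\gamma_{w_1}\circ\dots\circ\gamma_{w_k}$, $y_w=\gamma_w(0)$ and $I_w=\gamma_w(I)$. For $w\in\cA^n$, the intervals $I_w$ are disjoint, lie in $\{\chi=1\}$, and have length comparable to $h$, with constants depending on the surface. Define
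\[
\sS v=(v(y_w))_{w\in\cA^n},\qquad [v]^2=\sum_{w\in\cA^n}|I_w|\int_{I_w}|v'|^2 .
\]
Taking both components into account, $\sS v\in\C^N$ with $N=2A^n$. We use the Euclidean norm $|\cdot|$ on $\C^N$.

\begin{lemma}\label{cone}
There is a unitary $N\times N$ matrix $\sU$, independent of $\omega$, such that for all $\omega\in\Omega$ and $v\in H^1(\R)^2$,
\[
|\sS L_\lambda v-\zeta\,\sU\,\sS v|\le C\big(\eta|\sS v|+[v]\big),\qquad [L_\lambda v]\le C\eta\big(|\sS v|+[v]\big).
\]
\end{lemma}

\begin{proof}
Fix a component and a word $w\in\cA^{n-1}$. For $a,b\in\cA$, consider the functions $V_a=v\circ\gamma_{aw}$ and $W_b=(L_\lambda v)\circ\gamma_{wb}$ on $I$. Since $\gamma_w(x)=y_w\pm J^{1-n}x$, formula (\ref{L}) becomes
\begin{equation}\label{block}
W_b(x)=\frac{\zeta}{\sqrt A}\sum_{a}e^{i\vartheta a\gamma_b(x)}\,d_a\,V_a(\gamma_b(x)),
\end{equation}
where
\[
\vartheta=\pm\frac{2\pi}{A}\,\frac{\lambda}{\Lambda_n},\qquad d_a=\varepsilon_ae^{i\lambda(T_a-T+\kappa ay_w)} .
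\]
By Hypothesis \ref{H}(iv), $d_a=d_a^0+O(\eta)$, where $d_a^0$ is the value at $\omega=0$ and has modulus one.

For $x\in I$, we have $(\lambda/\Lambda_n)\gamma_b(x)=b+e_b$ with $|e_b|\le C\eta^2$. Let $\mathsf F=A^{-1/2}(e^{\pm2\pi iab/A})_{b,a}$, which is unitary. Expanding the exponential gives
\[
A^{-1/2}\big(e^{i\vartheta a\gamma_b(x)}\big)_{b,a}=\sum_{k\ge0}\frac{(\pm2\pi i)^k}{k!}\operatorname{diag}(e_b^k)\,\mathsf F\,\operatorname{diag}\big((a/A)^k\big)=\mathsf F+O(\eta^2)
\]
in operator norm. In particular, this matrix is bounded.

Write $V=(V_a)_a$ and $[V]^2=|I|\int_I|V'|^2$, and similarly for $W$. We have
\[
V(\gamma_b(x))=V(0)+\int_I\mathbf 1_b(x')V'(x')\,dx',
\]
where $\mathbf 1_b$ is the signed indicator function of the segment from $0$ to $\gamma_b(x)$. Apply the matrix bound for each $x'$, and then Minkowski's inequality. As $\int_I|V'|\le[V]$, we get
\begin{equation}\label{val}
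\big|W(x)-\zeta\,\mathsf F\operatorname{diag}(d_a^0)V(0)\big|\le C\big(\eta|V(0)|+[V]\big),\qquad x\in I.
\end{equation}

Next, differentiate (\ref{block}). The terms in which the derivative falls on the exponential have the form (\ref{block}) with $V_a$ replaced by $\pm i\vartheta aV_a/J$, and $|\vartheta a|\le4$. By the argument just given, their norm is at most $CJ^{-1}(|V(0)|+[V])$ for each $x$. Since $|I|=4A$, they contribute at most $C\eta^2(|V(0)|+[V])$ to $[W]$.

For the other terms, use the Cauchy--Schwarz inequality in $a$. The square of their contribution to $[W]$ is at most
\[
C|I|\sum_b\int_IJ^{-2}|V'(\gamma_b(x))|^2dx\le CJ^{-1}[V]^2,
\]
because the intervals $\gamma_b(I)$ are disjoint and contained in $I$. As $J^{-1/2}\le\eta$, we obtain
\begin{equation}\label{der}
[W]\le C\eta\big(|V(0)|+[V]\big).
\end{equation}

Each word of length $n$ is uniquely of the form $aw$, and uniquely of the form $wb$. So the blocks $\mathsf F\operatorname{diag}(d_a^0)$, which map the coordinates $(aw)_a$ to the coordinates $(wb)_b$, form a unitary matrix $\sU$. The quantity $|I_w|\int_{I_w}|v'|^2$ is invariant under affine changes of variable. The lemma follows by summing the squares of (\ref{val}) at $x=0$ and of (\ref{der}).
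\end{proof}

\subsection{A Grushin problem}

Fix a Schwartz function $\varphi$ whose Fourier transform is supported in $[-4,4]$, with $\varphi(0)=1$ and $\varphi(k)=0$ for $k\in\Z\setminus\{0\}$. For $z\in\C^N$, define on each component
\[
\phi_z(y)=\sum_{w\in\cA^n}z_w\,\varphi\big(J^{n-1}(y-y_w)\big).
\]
Since $4J^{n-1}\le|\kappa|A/h$, this function satisfies the assumption of Proposition \ref{red}. Two of the points $J^{n-1}y_w$ either differ by a nonzero integer or are at least $J/2$ apart. Moreover $J^{n-1}|I_w|=4\eta^2$. Schur's test therefore gives
\begin{equation}\label{phi}
|\sS\phi_z-z|+[\phi_z]\le C\eta^2|z|,\qquad \|\phi_z\|_{L^2}\le C_*h^{1/2}|z|.
\end{equation}
Consider the holomorphic family of operators from $H^2(X)\oplus\C^N$ to $L^2(X)\oplus\C^N$ given by
\[
\mathcal G(u,z)=\big((P_{\rm sc}-h^2\lambda^2)u-h\,\mathcal I\phi_z,\ \ \sS\mathcal Tu\big).
\]

\begin{proposition}\label{grushin}
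For $n$ large and $\omega\in\Omega$, the operator $\mathcal G$ is invertible. Define $E(\lambda)$ by $\mathcal G^{-1}(0,z_+)=(u,E(\lambda)z_+)$. Then
\begin{equation}\label{E}
\|E(\lambda)-(1-\zeta\,\sU)\|\le C\eta ,
\end{equation}
and the resonances in $h^{-1}+\Omega$ are the zeros of $\det E$, with the same multiplicities.
\end{proposition}

\begin{proof}
Suppose that $\mathcal G(u,z)=(0,z_+)$. Then $v=\mathcal Tu$ satisfies (\ref{model}) with $\phi=\phi_z$, and $\sS v=z_+$. Put $Y=|z_+|+[v]+|z|$.

We first show that $r$ is negligible. For any measurable $\mathcal E\subset I$, the Cauchy--Schwarz inequality in (\ref{L}) gives
\[
\|\chi L_\lambda f\|_{L^2(\mathcal E)}\le 2\sqrt A\,|e^{i\lambda T}|\,\|f\|_{L^2(\bigcup_a\gamma_a(\mathcal E))},
\]
and $2\sqrt A|e^{i\lambda T}|=2|\zeta|\sqrt J\le J^{2/3}$. Iterate (\ref{model}) $n$ times. Since $J^n\le C_*/h$, we get
\[
\|v\|_{L^2}\le C_*h^{-2/3}\Big(\|v\|_{L^2(\bigcup_{w\in\cA^n}I_w)}+\|\phi_z\|_{L^2}+\|r\|_{L^2}\Big).
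\]
The first two terms in the bracket are at most $C_*h^{1/2}Y$. The third is at most $C_*h(\|v\|_{L^2}+\|\phi_z\|_{L^2})$, and can be absorbed for $h$ small. Hence
\begin{equation}\label{glob}
\|v\|_{L^2}+\|u\|_{L^2}\le C_*h^{-1/6}Y,\qquad \|r\|_{H^1_h}\le C_*h^{5/6}Y.
\end{equation}
By the Sobolev inequality on each $I_w$,
\[
|\sS r|+[r]\le C_*h^{-1/2}\|r\|_{H^1_h}\le C_*h^{1/3}Y\le\eta Y
\]
for $n$ large.

Now use (\ref{model}) on the intervals $I_w$, where $\chi=1$. By Lemma \ref{cone} and (\ref{phi}),
\[
[v]\le C\eta Y,\qquad |z_+-\zeta\,\sU z_+-z|\le C\big(\eta Y+[v]\big)\le C\eta Y.
\]
As $\eta$ is small, this implies $Y\le C|z_+|$, and then
\[
|z-(1-\zeta\,\sU)z_+|\le C\eta|z_+| .
\]
In particular, $z_+=0$ forces $Y=0$, and $u=0$ by (\ref{glob}). So $\mathcal G$ is injective. It is Fredholm of index zero by (A1), hence invertible, and (\ref{E}) holds. The last assertion is the Schur complement formula, see (A1).
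\end{proof}

\subsection{Proof of Theorem \ref{band}}

Use the variable $s=T(\omega+i\nu)$, so that $\zeta=e^{iT/h}e^{is}$. Since $\sU$ is unitary,
\[
\|(1-\zeta\,\sU)^{-1}\|\le\big|1-e^{-\Im s}\big|^{-1}.
\]
By (\ref{E}), the matrix $E$ is invertible throughout $\Omega$ unless $|\Im s|\le C\eta$. This proves the first assertion.

To count the zeros, set
\[
f=N^{-1}\log|\det E|,\qquad f_0=N^{-1}\log|\det(1-\zeta\,\sU)|
\]
on the rectangle $\{|\Re s|<10,\ |\Im s|<2\}$. Both functions are subharmonic, are at most $C$, and are at least $-C$ at $s=i$. By the Riesz representation, they are bounded by absolute constants in $L^2$ on fixed compact subsets of the rectangle. Where $|\Im s|\ge\sqrt\eta$, (\ref{E}) gives $|f-f_0|\le C\sqrt\eta$. Using the Cauchy--Schwarz inequality on the remaining strip, we get
\[
\|f-f_0\|_{L^1(|\Re s|\le7,\ |\Im s|\le1)}\le C\eta^{1/4}.
\]

Take a nonnegative $\psi_0\in C_c^\infty((-2\pi,2\pi))$ with $\sum_{k\in\Z}\psi_0(\cdot+2\pi k)=1$, and $\psi_1\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. The zeros of $\det(1-\zeta\,\sU)$ are real in the variable $s$, and there are exactly $N$ of them in each period $2\pi$. Pairing $f$ and $f_0$ with the Laplacian of $\psi_0(\Re s)\psi_1(\Im s)$ therefore gives
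\[
\sum_{\lambda}\psi_0\big(T(\Re\lambda-h^{-1})\big)=2A^n\big(1+O(\eta^{1/4})\big),
\]
where the sum runs over the resonances with $\Im\lambda\ge-\nu-1/T$.

Finally, sum this identity over $h^{-1}\in\frac{2\pi}{T}\Z$. For an upper bound, use all the windows which meet $\mathcal J$. For a lower bound, use those contained in $\mathcal J$. In both cases there are $T|\mathcal J|/2\pi+O(1)$ windows, and the count follows. \qed

\appendix
\section{Reminder of semiclassical analysis}\label{app}

Let $X$ be Euclidean near infinity, $P=-h^2\Delta$, and $\lambda=h^{-1}+\omega$ with $\omega$ bounded.

\paragraph{(A1) Complex scaling and Grushin problems}
Complex scaling in the ends gives an operator $P_{\rm sc}$ which coincides with $P$ on an arbitrarily large compact set. For $h$ small, $P_{\rm sc}-h^2\lambda^2:H^2(X)\to L^2(X)$ is Fredholm of index zero. It fails to be invertible exactly at the resonances, and multiplicities agree \cite[\S4.5]{DZ}, \cite[\S3]{NZ09}. Suppose that bordering it by holomorphic operators from and to $\C^N$ yields an invertible family. Then the resonances are, with multiplicity, the zeros of the determinant of the $N\times N$ corner of the inverse \cite[Appendix C]{DZ}.

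\paragraph{(A2) Propagation estimates}
Let $(P_{\rm sc}-h^2\lambda^2)u=hf$, where $f$ is microlocalized in a compact subset $\mathcal S$ of phase space over the unscaled region. Let $B$ be a compactly microsupported pseudodifferential operator over that region.
\begin{itemize}
\item If every trapped trajectory meets the elliptic set of $B$, then $\|u\|\le C_*(\|Bu\|+\|f\|)$.
\item If $WF_h(B)$ is disjoint from $\mathcal S$, and all backward trajectories from $WF_h(B)\cap S^*X$ go to infinity without meeting $\mathcal S$, then $\|Bu\|=O(h^\infty)(\|u\|+\|f\|)$.
\end{itemize}
Both statements follow from ellipticity in the scaled region and propagation of singularities \cite[\S6.2 and Appendix E]{DZ}.

\paragraph{(A3) Flow boxes}
The principal symbol of a Fourier integral operator associated to a canonical transformation is a section of the Maslov bundle, once divided by the canonical half-density. We call the operator \emph{flat} if this section is locally constant and of modulus one. Products and adjoints of flat operators are flat \cite[\S25.2]{Ho}.

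Consider an embedded tube of trajectories over a transverse disc with symplectic coordinates $(y,\kappa\xi)$, and let $s$ be the flow time. There is a flat operator $U:L^2(X)\to L^2(\R_s\times\R_y)$ quantizing the flow box coordinates, such that microlocally near the tube
\[
U^*U=1+O(h),\qquad U(P-1)=2hD_sU+O(h^2).
\]
The second identity holds because the subprincipal symbols vanish, so that the transport equation only asks the symbol of $U$ to be constant along the flow \cite[\S25.2]{Ho}. In a source-free tube, solutions thus have the form $Uu=e^{i\omega s}v(y)+O(h)$.

On the overlap of two tubes, the transition operator is flat. By stationary phase, the two functions $v$ are then related, up to $O(h)$, by a flat operator quantizing the Poincar\'e map, followed by multiplication by $e^{i\omega t}$, where $t$ is the flight time between the two discs. This is the quantum monodromy of \cite{SZ02,NSZ11}.

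\begin{thebibliography}{NSZ14}
\bibitem[DD13]{DD} K. Datchev and S. Dyatlov, Fractal Weyl laws for asymptotically hyperbolic manifolds, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[Dy19]{Dy19} S. Dyatlov, Improved fractal Weyl bounds for hyperbolic manifolds, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem[DJ17]{DJ} S. Dyatlov and L. Jin, Resonances for open quantum maps and a fractal uncertainty principle, \emph{Comm. Math. Phys.} 354 (2017).
\bibitem[DZ19]{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.
\bibitem[GS87]{GS} C. G\'erard and J. Sj\"ostrand, Semiclassical resonances generated by a closed trajectory of hyperbolic type, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem[GLZ04]{GLZ} L. Guillop\'e, K. Lin and M. Zworski, The Selberg zeta function for convex co-compact Schottky groups, \emph{Comm. Math. Phys.} 245 (2004).
\bibitem[GZ99]{GZ} L. Guillop\'e and M. Zworski, The wave trace for Riemann surfaces, \emph{Geom. Funct. Anal.} 9 (1999).
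\bibitem[H\"o85]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.
\bibitem[In15]{Ing2} M. Ingremeau, Distorted plane waves on manifolds of nonpositive curvature, arXiv:1512.06818.
\bibitem[LSZ03]{LSZ} W. Lu, S. Sridhar and M. Zworski, Fractal Weyl laws for chaotic open systems, \emph{Phys. Rev. Lett.} 91 (2003).
\bibitem[Na14]{Naud} F. Naud, Density and location of resonances for convex co-compact hyperbolic surfaces, \emph{Invent. Math.} 195 (2014).
\bibitem[NSZ11]{NSZ11} S. Nonnenmacher, J. Sj\"ostrand and M. Zworski, From open quantum systems to open quantum maps, \emph{Comm. Math. Phys.} 304 (2011).
\bibitem[NSZ14]{NSZ14} S. Nonnenmacher, J. Sj\"ostrand and M. Zworski, Fractal Weyl law for open quantum chaotic maps, \emph{Ann. of Math.} 179 (2014).
\bibitem[NZ07]{NZ07} S. Nonnenmacher and M. Zworski, Distribution of resonances for open quantum maps, \emph{Comm. Math. Phys.} 269 (2007).
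\bibitem[NZ09]{NZ09} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, \emph{Acta Math.} 203 (2009).
\bibitem[Sj90]{Sj90} J. Sj\"ostrand, Geometric bounds on the density of resonances for semiclassical problems, \emph{Duke Math. J.} 60 (1990).
\bibitem[SZ02]{SZ02} J. Sj\"ostrand and M. Zworski, Quantum monodromy and semi-classical trace formulae, \emph{J. Math. Pures Appl.} 81 (2002).
\bibitem[SZ07]{SZ07} J. Sj\"ostrand and M. Zworski, Fractal upper bounds on the density of semiclassical resonances, \emph{Duke Math. J.} 137 (2007).
\bibitem[Zw17]{Zw17} M. Zworski, Mathematical study of scattering resonances, \emph{Bull. Math. Sci.} 7 (2017).
\end{thebibliography}
\end{document}
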